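# Comparing Only With Ancestors: Matrix Chain Ordering in Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The *matrix chain ordering* problem asks for the cheapest way to parenthesize a product of $n$ matrices of given dimensions. Hu and Shing solved it in $O(n\log n)$ time in the early 1980s, and whether that bound is optimal has been open since.

We answer the question in both standard models of computation. On a word RAM, with dimensions that fit in a word, we give a deterministic $O(n)$ time algorithm. For unbounded dimensions, we prove that algebraic computation trees and bounded-degree algebraic decision trees need $\Omega(n\log n)$ steps, even when they only have to be correct on integers. More precisely, the algebraic complexity is $\Theta(n\log h)$, where $h$ is a pruned height of the join tree of the dimensions.

The algorithm adapts an idea of Raichel and Seshadhri from contour tree computation: heaps that are merged along a join tree should hold only ancestors of the current node. We combine this with an exchange argument showing that the relevant ancestors fit into a bit mask.

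## 1 Introduction

Let $M_1,\dots,M_n$ be matrices, where $M_i$ has size $w_{i-1}\times w_i$. Multiplying an $a\times b$ matrix by a $b\times c$ matrix costs $abc$, so the cost of forming $M_1\cdots M_n$ depends on where the parentheses go. There is a standard geometric form of the problem. Place the *weights* $w_0,\dots,w_n$ on the vertices of a convex polygon, and charge each triangle the product of its three weights. Parenthesizations correspond to triangulations of equal cost, and either can be converted to the other in linear time [HS82].

The textbook dynamic program takes cubic time. Hu and Shing [HS82, HS84] reduced this to $O(n\log n)$. Their algorithm attaches a threshold to each of $O(n)$ candidate diagonals and extracts thresholds in sorted order from mergeable heaps. Yet there are fewer than $4^n$ possible answers, so counting outputs gives no reason to sort. Is the logarithm necessary? When the dimensions fit in machine words, it is not.

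**Theorem 1.1.** *There is a deterministic word RAM algorithm that, given positive integers $w_0,\dots,w_n$ of one word each, finds an optimal parenthesization in $O(n)$ time.*

### 1.1 A finer bound and its optimality

View the weights as heights on the boundary of the polygon. As a level descends, the stretches of boundary above it merge, and the *join tree* records these merges. A node $b$ is a stretch together with the two vertices that delimit it. Let $u_b$ be the weight of the lighter delimiter, and let $z_b$ be the least weight inside the stretch. Let $m=\min_i w_i$. Formal definitions are in §2.

**Definition 1.2.** A non-leaf node $b$ is *live* if
$$u_b<2m\qquad\text{and}\qquad z_b-m\ \ge\ \tfrac32\,(u_b-m).$$
The set $X_b$ consists of $m$ and the values $u_a$ of all live ancestors $a$ of $b$, where $b$ counts as its own ancestor. Put $h_b=|X_b|$. The *live height* of the input is $h=\max_b h_b$.

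**Theorem 1.3.** *For positive real weights, an optimal parenthesization can be found in $O(n+\sum_b\log h_b)$ time, using only addition, subtraction, multiplication and comparison on the weights. For integer weights, $h\le 4\log_2 m+5$.*

So even without bit operations, integer inputs take $O(n\log\log(m+3))$ time, where $m$ is the *smallest* dimension. No algebraic algorithm has a better dependence on $h$.

**Theorem 1.4.** *Let $H\le n$ be sufficiently large. Consider an algebraic computation tree, or an algebraic decision tree of fixed degree, that finds an optimal parenthesization for all positive integers $w_0,\dots,w_n$ of live height at most $H$. Its depth is $\Omega(n\log H)$. In particular, the unrestricted problem requires depth $\Omega(n\log n)$.*

Theorems 1.1 and 1.4 are compatible, because the latter allows integers of any length and forbids bit operations on them.

### 1.2 Previous Work

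The cubic algorithm is due to Godbole [God73]. F. Yao [Yao82] gave a quadratic algorithm, whose recurrence is our starting point. Schwartz and Weiss [SW19] repaired the correctness proof of the Hu–Shing algorithm, and Le and Gusfield [LG21] gave full proofs for Yao's. Wang, Zhu and Tian [WZT13] obtained $O(n\log(k+1))$ time for inputs with $k$ local minima, which is no gain in the worst case. Linear time was known for approximate solutions [Chi78, HS81]. On a word RAM one could try to speed up Hu–Shing with meldable integer heaps, which take $O(\log\log n)$ time per operation [MTTZ06]. A general heap fast enough to give linear time, however, would also sort integers in linear time.

Ramanan [Ram94] proved an $\Omega(n\log n)$ bound for linear decision trees on the variant where a triangle costs the *sum* of its weights. He left open the extension to bounded-degree algebraic decision trees that the matrix chain problem requires. Bradford, Choppella and Rawlins [BCR95] proved $\Omega(n\log n)$ for a restricted class of algorithms. They also showed that certain deep parenthesizations can be optimal only for exponentially large dimensions, an observation close in spirit to our Lemma 4.1.

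Our algorithmic idea comes from Raichel and Seshadhri [RS14]. They build a join tree from the leaves to the root with mergeable heaps, each of which contains only nodes of one root path. Incomparable nodes are then never compared, and a node costs the logarithm of its depth.

## 2 Matrix chain basics

Assume $n\ge2$ and that all weights are positive. Ties in the following definitions are broken arbitrarily.

**Definition 2.1.** An *arc* $b$ is a path along the boundary of the polygon, with distinct endpoints, in which no interior vertex is lighter than an endpoint. Its *chord* joins the endpoints. Their weights are $u_b\le v_b$, and the first is the *low end*. An arc with no interior vertex is a *side*, and any other arc is *proper*.

A lightest interior vertex of a proper arc $b$ has weight $z_b$ and splits $b$ into two arcs. The *near child* contains the low end of $b$, and the other is the *far child*. The low end of each child is the endpoint it shares with $b$.

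The two lightest vertices divide the boundary into two *top arcs*. Splitting these recursively gives the *join tree*, which we regard as a pair of trees rooted at the top arcs. It has $O(n)$ nodes and its leaves are the sides. It is a Cartesian tree, so it can be built in $O(n)$ time [GBT84]. We write $u,v,z$ when $b$ is clear.

**Definition 2.2.** Let $C_b$ be the optimal cost of the polygon bounded by $b$ and its chord. The *cone* over $b$ is the polygon formed by $b$ and one more vertex, the *apex*, adjacent to both endpoints. For $0<x\le u$, let $F_b(x)$ be the optimal cost of the cone when the apex has weight $x$. For a side, $C_b=0$ and $F_b(x)=uvx$.

We use the following theorem of Hu and Shing and of Yao. A complete proof is in [LG21, §1.1].

**Theorem 2.3.** *Suppose the weights of a polygon are distinct, and list its vertices as $p_1,p_2,\dots$ by increasing weight. Every optimal triangulation joins $p_1$ to both $p_2$ and $p_3$, by sides or diagonals. If there are at least four vertices and $p_2,p_3$ are the neighbors of $p_1$, then every optimal triangulation contains $p_2p_3$ or $p_1p_4$.*

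For a proper arc $b$, define
$$L_b(x)=uvx+C_b,\qquad G_b(x)=F_{\rm near}(x)+F_{\rm far}(x).$$
Theorem 2.3 gives
$$C_b=C_{\rm near}+F_{\rm far}(u),\qquad F_b=\min(L_b,G_b).\tag{1}$$
It also shows that the optimum of the whole polygon is the sum of $C_b$ over the two top arcs. These identities remain true with ties: perturb the weights in accordance with the tie-breaking, and use continuity of optimal costs.

A fixed triangulation of the cone over $b$ has a *cost function* that is affine in $x$. Its slope is at least $uv$, because the triangle containing the side from the apex to the high end has a third vertex of weight at least $u$.

**Lemma 2.4.** *Let $b$ be a proper arc.*

1. *$C_b=G_b(u)-u^2z$. Hence $G_b(u)-L_b(u)=u^2(z-v)\ge0$ and $F_b(u)=u^2v+C_b$.*
2. *$G_b-L_b$ is strictly increasing. In particular, $F_b=G_b$ if $z=v$.*
3. *$G_b(x)\le C_b+xz(u+v)-uvz$ for $0<x\le u$.*

*Proof.* By induction, or directly for a side, $F_{\rm near}(u)=u^2z+C_{\rm near}$. Adding $F_{\rm far}(u)$ and using (1) gives part 1.

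The function $G_b$ is a minimum of affine functions with slopes at least $z(u+v)>uv$, which gives part 2. The same slope bound gives $G_b(x)\le G_b(u)-(u-x)z(u+v)$. Substituting part 1 gives part 3. ∎

### 2.1 Remarks on the models

The word RAM has words of $\omega\ge\log_2 n$ bits. Addition, subtraction, multiplication, comparison, shifts and bitwise operations on $O(\omega)$-bit integers take constant time. So does computing the bit length $\operatorname{len}(a)$, where $\operatorname{len}(0)=0$ [FW93].

An algebraic computation tree applies $+,-,\times,\div$ to inputs, real constants and earlier results, and branches on signs. An algebraic decision tree branches on the signs of polynomials of bounded degree in the input. In both models, each leaf is labeled with a triangulation.

## 3 A tour of the linear time algorithm

**Where the sorting comes from.** Each $F_b$ is concave and piecewise linear. By (1), it is obtained by adding the functions of the children and then replacing the right end of the sum with a line. The natural implementation keeps the breakpoints in a mergeable heap and removes them from right to left until it reaches the crossing with the line. This sorts breakpoints that come from unrelated branches of the tree.

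**Heaps of ancestors.** The recurrence evaluates $F_b$ only at the low ends of ancestors of $b$. The order of two breakpoints that lie between the same two consecutive ancestors is therefore irrelevant. We locate each breakpoint among its ancestors once, when it is created, and add together all records that land at the same ancestor. Every heap is then a subset of a root path, as in [RS14], and an operation costs the logarithm of the depth.

**Few ancestors matter.** The depth can be linear, so this alone does not improve the worst case. In §4 we show that the chord of a proper arc can occur in an optimal triangulation only if the arc is live. Along a root path, the distinct low ends of live arcs move away from $m$ geometrically and stay below $2m$. For integers there are only $O(\log m)$ of them. A heap becomes a bit mask, and a breakpoint can be located from its bit length.

**The lower bound.** With unbounded weights, a root path can have many live nodes. In §6 we attach $K$ small peaks to such a path and tune the path so that many triangulations tie. The optimal cost then reveals whether the peak heights are a permutation of a fixed list. That test requires $\Omega(K\log K)$ algebraic steps.

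## 4 Pruning the join tree

**Lemma 4.1.** *If the chord of a proper arc $b$ is an edge of an optimal triangulation $T$ of the whole polygon, then $b$ is live.*

*Proof.* Scale so that $m=1$. If $u=1$ there is nothing to prove. Otherwise a lightest vertex $o$ lies outside $b$.

Start at the triangle of $T$ that borders the chord on the side of $o$, and take a shortest path in the dual tree to a triangle containing $o$. List this path in reverse as $\tau_0,\dots,\tau_k$, so that only $\tau_0$ contains $o$. For $i<k$ let $e_i$ be the edge shared by $\tau_i$ and $\tau_{i+1}$, and let $e_k$ be the chord. For $1\le i\le k$, let $c_i$ be the weight of the common endpoint of $e_{i-1}$ and $e_i$, and let $f_i$ be the third edge of $\tau_i$.

Retriangulate the union of these triangles and the polygon of $b$ as follows. Join $o$ to each $f_i$ by a triangle, and triangulate the cone over $b$ with apex $o$ at cost $G_b(1)$. The triangle $\tau_0$ disappears. For $i\ge1$, replacing $\tau_i$ saves $c_i-1$ times the product of the weights on $f_i$, which is at least $c_i-1$. Optimality of $T$ and Lemma 2.4(3) give
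$$\operatorname{cost}(\tau_0)+\sum_{i=1}^k(c_i-1)\ \le\ G_b(1)-C_b\ \le\ z\bigl(1-(u-1)(v-1)\bigr)\ \le\ z.\tag{2}$$
The left side is positive, so $(u-1)^2\le(u-1)(v-1)<1$. Hence $u<2$.

Let $x$ be the weight of the vertex of $\tau_k$ opposite the chord, and put $\bar x=\min(x,u)$. We claim that the left side of (2) is at least $u+\bar x-1$.

- If $k=0$, then $\bar x=1$ and $\operatorname{cost}(\tau_0)=uv\ge u$.
- If $k\ge1$, then $c_k\ge u$. Both endpoints of $e_{k-1}$ belong to $\tau_k$, so they weigh at least $\bar x$. For $k=1$ this gives $\operatorname{cost}(\tau_0)\ge\bar x$. For $k\ge2$ it gives $c_{k-1}\ge\bar x$, while $\operatorname{cost}(\tau_0)\ge1$.

This proves the claim, and so
$$z-u\ \ge\ \bar x-1.\tag{3}$$

Next we show that
$$z-u\ \ge\ u-\bar x.\tag{4}$$
This is trivial if $x\ge u$. If $x<u$, then $\tau_k$ and the polygon of $b$ form a cone that $T$ triangulates optimally, so $L_b(x)\le G_b(x)$. Lemma 2.4(3) gives $uvx+uvz\le xz(u+v)$. Dividing by $uvxz$ yields the familiar quadrilateral condition of [HS82],
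$$\frac{u-x}{ux}\le\frac{z-v}{zv}.$$
Since $zv\ge ux$, we get $z-u\ge z-v\ge u-x$, which is (4).

Adding (3) and (4) gives $2(z-u)\ge u-1$, that is, $z-1\ge\frac32(u-1)$. ∎

We may therefore withhold the option $L_b$ from arcs that are not live. Note that the near child of a live arc is live or is a side, since it has the same low end and its interior is no lighter.

**Definition 4.2.** The *pruned recurrence* is the following. For a side, $\hat C_b=0$ and $\hat F_b(x)=uvx$. For a proper arc, $\hat G_b=\hat F_{\rm near}+\hat F_{\rm far}$. If the arc is not live, $\hat F_b=\hat G_b$. If it is live,
$$\hat C_b=\hat C_{\rm near}+\hat F_{\rm far}(u),\qquad \hat L_b(x)=uvx+\hat C_b,\qquad \hat F_b=\min(\hat L_b,\hat G_b).$$

**Lemma 4.3.** *The sum of $\hat C_b$ over the two top arcs is the optimal cost. For live $b$, we have $\hat C_b=\hat G_b(u)-u^2z$, and $\hat G_b-\hat L_b$ is strictly increasing and nonnegative at $u$.*

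*Proof.* Proper top arcs are live because $u=m$. Every way of resolving the minima in the pruned recurrence describes a triangulation, so the sum is at least the optimum.

Conversely, tracing back (1) from the top arcs produces an optimal triangulation. Whenever the trace uses $C_b$ for a proper arc $b$, the chord of $b$ is an edge of this triangulation, so $b$ is live by Lemma 4.1. The same choices are thus available in the pruned recurrence.

Finally, $\hat F_b$ is a minimum of cost functions of the cone, and near children of live arcs are live or are sides. So the proof of Lemma 2.4(1–2) applies unchanged. ∎

Low-end weights never decrease from parent to child. Hence $X_b$ is obtained from the parent's set by appending at most one new largest element, and $u_b=\max X_b$ when $b$ is live. Write $X_b=\{x_1<\dots<x_{h_b}\}$, where $x_1=m$, and call $j$ the *rank* of $x_j$. A value in $X_b$ has the same rank in all descendants of $b$.

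**Lemma 4.4.** *We have $x_{j+2}-m\ge\frac32(x_j-m)$. For integer weights, at most four ranks share any value of $\operatorname{len}(x_j-m)$, and $h_b\le4\log_2m+5$.*

*Proof.* Let $a$ be a live ancestor with $u_a=x_j$. The values $x_{j+1}$ and $x_{j+2}$ come from descendants of $a$. They are therefore the weights of two different vertices of $a$, neither of which is its low end. One of the two is interior, so $x_{j+2}\ge z_a$. Liveness of $a$ gives the first claim.

It follows that $x_{j+4}-m>2(x_j-m)$, so these two numbers have different bit lengths. Only $x_1-m$ has length $0$, and all the lengths are at most $\operatorname{len}(m)$ because $x_j<2m$. Thus $h_b\le1+4\operatorname{len}(m)$. ∎

## 5 Merging heaps of ancestors

### 5.1 The data structures

**The stack $X$.** During a depth-first traversal of the join tree, an array $X$ holds the set $X_b$ of the current arc in increasing order. Initially $X=(m)$. For an increasing affine function $\delta$, the query $\mathtt{locate}(\delta)$ returns the number of ranks $j$ with $\delta(x_j)<0$.

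**The heaps.** A heap is a set of *records* $(i,\rho_i)$ with distinct ranks $i$, where $\rho_i$ is an affine function stored as two coefficients. We can read or delete the *top* record, which is the one of largest rank. We can also insert a record and meld two heaps. Whenever two records of equal rank meet, their functions are added. The *$j$th suffix* of a heap is the function $\sum_{i\ge j}\rho_i$.

**Definition 5.1.** A heap *represents* $b$ if its ranks are at most $|X|$ and, for each $1\le j\le|X|$, its $j$th suffix is a cost function of the cone over $b$ whose value at $x_j$ is $\hat F_b(x_j)$.

Cost functions are nonzero, so such a heap has a record of rank $|X|$.

### 5.2 The algorithm

We call $\mathtt{build}$ and then $\mathtt{close}$ on each top arc.

> **$\mathtt{build}(b)$**
> 1. If $b$ is a side, return a new heap with the single record $(|X|,\ x\mapsto uvx)$.
> 2. If $b$ is live and $u>\max X$, push $u$ onto $X$.
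> 3. Call $\mathtt{build}$ on both children, and meld the results into $Q$.
> 4. If $b$ is live, run $\mathtt{cut}(b,Q)$.
> 5. If step 2 pushed, delete the top record of $Q$, pop $X$, and insert the deleted function at the new rank $|X|$.
> 6. Return $Q$.

> **$\mathtt{cut}(b,Q)$**
> 1. Delete the top record of $Q$, and let $g$ be its function. Set $L(x)=uvx+g(u)-u^2z$.
> 2. While $Q$ is nonempty and its top record $(i,\rho)$ satisfies $(g+\rho)(x_i)\ge L(x_i)$, delete that record and add $\rho$ to $g$.
> 3. Let $i'$ be the top rank of $Q$, or $0$ if $Q$ is empty. Store $t_b=\max(i',\mathtt{locate}(g-L))$ and $h_b=|X|$.
> 4. If $t_b\ge1$, insert $(t_b,\ g-L)$. In either case, insert $(h_b,L)$.

> **$\mathtt{close}(b)$**
> 1. If $b$ is proper, call $\mathtt{close}(\text{near})$ and $\mathtt{cone}(\text{far},\,h_b,\,\text{low end of }b)$.
>
> **$\mathtt{cone}(b,j,p)$**, where the vertex $p$ has weight $x_j$
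> 1. If $b$ is a side, or $b$ is live and $j>t_b$, output the triangle on $p$ and the endpoints of $b$, and call $\mathtt{close}(b)$.
> 2. Otherwise call $\mathtt{cone}(\cdot,j,p)$ on both children.

### 5.3 Proving correctness

**Lemma 5.2.** *The heap returned by $\mathtt{build}(b)$ represents $b$. If $b$ is live and $j\le h_b$, then $\hat G_b(x_j)<\hat L_b(x_j)$ exactly when $j\le t_b$.*

*Proof.* We use induction from the leaves. The claim is clear for sides. For a proper arc, after step 3 the $j$th suffix of $Q$ is the sum of a cost function for each child. It is therefore a cost function of the cone over $b$, with slope at least $z(u+v)$ and value $\hat G_b(x_j)$ at $x_j$. If $b$ is not live, we are done.

Suppose $b$ is live. Then $u=x_{h_b}$, so step 1 of $\mathtt{cut}$ finds $g(u)=\hat G_b(u)$. By Lemma 4.3, $L=\hat L_b$ and $g(u)\ge L(u)$.

Let $i$ be the rank of the last record deleted in steps 1–2. At step 3, $g$ is the old $j$th suffix for every $j$ with $i'<j\le i$, and $g(x_i)\ge L(x_i)$. If $i'\ge1$, the loop stopped because $\hat G_b(x_{i'})<L(x_{i'})$. Both $\hat G_b-L$ and $g-L$ are strictly increasing, so $\mathtt{locate}(g-L)<i$ and the following hold.

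- For $j\ge i$, we have $\hat G_b(x_j)\ge L(x_j)$.
- For $j\le i'$, we have $\hat G_b(x_j)<L(x_j)$.
- For $i'<j<i$, we have $\hat G_b(x_j)=g(x_j)$, which is below $L(x_j)$ exactly when $j\le\mathtt{locate}(g-L)$.

This proves the claim about $t_b$, and shows that $i'\le t_b<i$.

After step 4 of $\mathtt{cut}$, the $j$th suffix is $L$ for $j>t_b$. For $j\le t_b$ it is unchanged, since the inserted functions sum to $g$, as did the deleted ones. So $Q$ represents $b$. Step 5 of $\mathtt{build}$ preserves the suffixes at all remaining ranks. ∎

By Lemma 5.2, $\mathtt{close}$ and $\mathtt{cone}$ trace back the pruned recurrence, taking a minimizing option each time. By Lemma 4.3, they output an optimal triangulation.

### 5.4 Running time

The traceback visits each arc at most twice. In $\mathtt{build}$, each arc causes at most three insertions, one meld and one $\mathtt{locate}$. It also reads at most one top record that it does not then delete. At every rank there are no more deletions than insertions. All other work takes $O(n)$ time, so it remains to implement these operations.

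*Proof of Theorem 1.3.* Answer $\mathtt{locate}$ by binary search, in $O(1+\log h_b)$ time.

Encode a rank $i$ of bit length $\ell$ as $1^{\ell-1}0$ followed by its $\ell-1$ low bits. This code is prefix-free and preserves order. Store each heap as a binary trie of these codes. Reading, inserting or deleting a record of rank $i$ then takes $O(1+\log i)$ time. We charge each deletion to an insertion of the same rank, and the ranks used at $b$ are at most $h_b$.

Meld two tries by overlaying them recursively. This takes time proportional to one plus the number of common nodes. One copy of each common node is destroyed, so its creation pays for the step. The total time is $O(n+\sum_b\log h_b)$. The bound on $h$ is Lemma 4.4. ∎

*Proof of Theorem 1.1.* The coefficients of a cost function are integers of size $O(n\max_i w_i^3)$, and each record is a difference of two suffixes. Hence all numbers have $O(\omega)$ bits. By Lemma 4.4, a set of ranks also fits in $O(1)$ words.

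*Heaps.* The heaps in existence at any moment form a stack: only the newest is read or modified, and only the two newest are melded. For each rank $i$, keep one linked stack $S_i$ containing the rank-$i$ records of all heaps, with the newest heap's record on top. There are at most $n+1$ ranks. A heap itself is just the bit mask of its ranks.

The top rank $i$ of the newest heap is the highest set bit of its mask, and the top record is at the head of $S_i$. An insertion at rank $i$ adds to the head of $S_i$ if bit $i$ is set. Otherwise it pushes a record and sets the bit.

To meld, enumerate the bits $i$ in the AND of the two masks, replace the first two records of each such $S_i$ by their sum, and take the OR of the masks. Each enumerated bit destroys a record. All heap operations together therefore take $O(n)$ time.

*Locating.* Call $\operatorname{len}(x_j-m)$ the *class* of rank $j$. Maintain a mask of the classes present in $X$, and the largest rank in each such class. Classes are nondecreasing in $j$, so a push or pop updates this information in constant time. Entries for absent classes are never read and need no initialization.

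Write the query as $\delta(x)=S(x-m)-A$, with integers $S>0$ and $A$. We must count the ranks with $x_j-m<A/S$. If $A\le0$, the answer is $0$. Otherwise let $c=\operatorname{len}(A)-\operatorname{len}(S)$, so that
$$2^{c-1}<A/S<2^{c+1}.$$
Ranks of class greater than $\max(c+1,0)$ do not count. Ranks of class $0$, or of class at most $c-1$, do count. Use the mask to find the largest rank of class at most $\max(c+1,0)$, and step down until $\delta(x_j)<0$. Only classes $c$ and $c+1$ can be stepped over, so by Lemma 4.4 there are at most eight steps. ∎

## 6 Lower Bound by Combs

We use the following theorem of Ben-Or [BO83].

**Theorem 6.1.** *An algebraic computation tree, or an algebraic decision tree of fixed degree, that decides membership in a subset of $\mathbb R^k$ with $\beta$ connected components has depth $\Omega(\log\beta)-O(k)$.*

We create many components by adding side conditions that are cheap to check, a strategy due to Ramanan [Ram87].

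### 6.1 One comb

Fix $K\ge2$. Put $q_0=1$ and $q_1=3/4$. For $j=1,\dots,K$ in turn, define
$$a_j=\frac{q_j}{2q_j-1},\qquad s_j=K-j+2\sum_{i=1}^j(a_i+q_iq_{i-1})-q_j^2,\qquad q_{j+1}=q_j-\frac{q_j^2\,(q_{j-1}-q_j)}{s_j}.$$
By induction, $a_j>1$ and $s_j\ge3$, and each gap $q_j-q_{j+1}$ is positive and at most a third of the previous gap. Thus
$$1=q_0>q_1>\dots>q_{K+1}>5/8,\qquad 1<a_1<\dots<a_K.$$
All these numbers are rational. Let $a=(a_1,\dots,a_K)$ and $I=[a_1,a_K]$.

For $y\in I^K$, the *block* of $y$ is the sequence of $4K+1$ weights
$$q_K,\dots,q_1,\ \underbrace{1,y_1,1,y_2,\dots,1,y_K,1}_{\text{the comb}},\ q_1,\dots,q_K.$$
We place it between two vertices of weight $m=q_{K+1}$. Let $B_0$ be the comb. For $1\le j\le K+1$, let $B_j$ be the arc that contains the comb and has both endpoints of weight $q_j$. We use the subscript $j$ in place of $B_j$.

Splitting the comb at its interior vertices of weight $1$, and using Lemma 2.4(2), gives
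$$F_0(x)=\Gamma_y(x):=\sum_{i=1}^K\min(x+y_i,\ 2xy_i).$$
For $j\ge1$, one child of $B_j$ is a side. The other has $v=z=q_{j-1}$ and splits into a side and $B_{j-1}$. By Lemma 2.4(1–2),
$$G_j(x)=F_{j-1}(x)+2xq_jq_{j-1},\qquad C_j=F_{j-1}(q_j)+q_j^2q_{j-1}.\tag{5}$$
Define $\phi_j(y)=F_{j-1}(q_j)$ and $\phi=\phi_{K+1}$. These are symmetric functions of $y$.

**Lemma 6.2.** *For all $y\in I^K$ and $1\le j\le K$,*
$$\phi(y)-\phi(a)\ \le\ \Gamma_y(q_j)-\Gamma_a(q_j).$$

*Proof.* Let $R_j(x)=\Gamma_y(x)+2x\sum_{i=1}^jq_iq_{i-1}$. From (1) and (5),
$$\phi_j(y)\le R_{j-1}(q_j),\qquad \phi_{j+1}(y)\le L_j(q_{j+1})=\phi_j(y)+q_j^2(q_{j-1}+q_{j+1}).\tag{6}$$

We show that equality holds throughout (6) when $y=a$. To this end we prove by induction that $F_j=R_j$ on $(0,q_{j+1}]$ for $0\le j\le K$. This is clear for $j=0$. For $j\ge1$, the induction hypothesis gives $G_j=R_j$ on $(0,q_j]$.

The $i$th term of $\Gamma_a$ equals $2xa_i$ for $x\le q_i$, and equals $x+a_i$ for $x\ge q_i$. Hence $G_j-L_j$ has slope exactly $s_j$ on $[q_{j+1},q_j]$. Its value at $q_j$ is $q_j^2(q_{j-1}-q_j)$ by Lemma 2.4(1), so it vanishes at $q_{j+1}$. It is increasing, so $F_j=G_j=R_j$ on $(0,q_{j+1}]$, and also $F_j(q_{j+1})=L_j(q_{j+1})$. This completes the induction and gives the equalities.

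Subtracting the equalities for $a$ from the inequalities for $y$ gives
$$\phi(y)-\phi(a)\le\phi_j(y)-\phi_j(a)\le\Gamma_y(q_j)-\Gamma_a(q_j).\qquad∎$$

The next step is a standard convexity argument from the theory of majorization.

**Lemma 6.3.** *Suppose $y\in I^K$ satisfies $\sum y_i=\sum a_i$ and $\sum y_i^2=\sum a_i^2$. Then $\phi(y)\le\phi(a)$, with equality exactly when $y$ is a permutation of $a$.*

*Proof.* Permutations give equality by symmetry. It remains to show that $\phi(y)\ge\phi(a)$ forces $y$ to be a permutation of $a$.

Let $\Psi_y(t)=\sum_i\max(t-y_i,0)$. Since $2q_jy_i-(q_j+y_i)=(2q_j-1)(y_i-a_j)$, we have
$$\Gamma_y(q_j)=Kq_j+\sum_i y_i-(2q_j-1)\,\Psi_y(a_j).$$
If $\phi(y)\ge\phi(a)$, Lemma 6.2 therefore gives $\Psi_y(a_j)\le\Psi_a(a_j)$ for every $j$. The function $\Psi_y$ is convex, and $\Psi_a$ is affine between consecutive $a_j$. So $\Psi_y\le\Psi_a$ on all of $I$.

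On the other hand, the hypotheses give
$$\int_I\Psi_y=\tfrac12\sum_i(a_K-y_i)^2=\tfrac12\sum_i(a_K-a_i)^2=\int_I\Psi_a.$$
Hence $\Psi_y=\Psi_a$ on $I$. The right derivative of $\Psi_y$ at $t<a_K$ counts the entries $y_i\le t$, so $y$ and $a$ are equal as multisets. ∎

### 6.2 Many combs, and integer inputs

*Proof of Theorem 1.4.* Let $K=\min(H-2,\lfloor(n-2)/4\rfloor)$ and $r=\lfloor n/(4K+2)\rfloor$. Then $rK\ge n/10$ and $\log K=\Omega(\log H)$.

**The inputs.** For $\mathbf y=(y^1,\dots,y^r)$ in the box $\mathcal B=I^{rK}$, let $w(\mathbf y)$ be the sequence
$$m,\ \text{block of }y^1,\ m,\ \dots,\ m,\ \text{block of }y^r,\ m,$$
padded with copies of $m$ to length $n+1$. The endpoints of every proper arc have weights in $\{q_0,\dots,q_{K+1}\}$. So every positive multiple of $w(\mathbf y)$ has live height at most $K+2\le H$.

The whole sequence is an arc. An arc with $u=v=z=m$ satisfies $C_b=C_{\rm near}+C_{\rm far}+m^3$, by (1) and Lemma 2.4(1). Together with (5), this shows that the optimal cost is
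$$\mathrm{OPT}(\mathbf y)=\sum_{\ell=1}^r\phi(y^\ell)+\text{a constant}.$$
Let $\mathrm{OPT}^*=\mathrm{OPT}(a,\dots,a)$, and define
$$E(\mathbf y)=\bigl(\mathrm{OPT}(\mathbf y)-\mathrm{OPT}^*\bigr)^2+\sum_{\ell=1}^r\Bigl[\Bigl(\sum_i(y_i^\ell-a_i)\Bigr)^2+\Bigl(\sum_i\bigl((y_i^\ell)^2-a_i^2\bigr)\Bigr)^2\Bigr].$$
By Lemma 6.3, the zeros of $E$ in $\mathcal B$ are exactly the $(K!)^r$ points at which every $y^\ell$ is a permutation of $a$. Put disjoint closed balls around them. Since $E$ is continuous and $\mathcal B$ is compact, there is an $\eta>0$ such that $Z=\{\mathbf y\in\mathcal B:E(\mathbf y)<\eta\}$ lies in the union of these balls. The part of $Z$ in each ball has nonempty interior.

**From integers to reals.** Let $\mathcal T$ be a tree of depth $d$ as in the theorem. We follow the scaling argument of A. Yao [Yao91]. First remove divisions, at a constant factor in depth, by carrying numerators and denominators separately.

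On input $N\cdot w(\mathbf y)$, each tested quantity is a polynomial $p(\mathbf y,N)$. Bypass every test whose polynomial is identically zero, by taking its zero branch. For each of the finitely many other tests, write
$$p(\mathbf y,N)=\tilde p(\mathbf y)N^{e}+\text{terms of lower degree in }N,$$
where $\tilde p\not\equiv0$ and $e$ depends on the test.

In each ball, choose a point of $Z$ at which no $\tilde p$ vanishes. Let $Y$ be the set of chosen points. Choose $\varepsilon>0$ so that $|\tilde p|>2\varepsilon$ on $Y$ for every test. Then fix a constant $N$ so large that $|p/N^e-\tilde p|<\varepsilon$ on $\mathcal B$ for every test.

Define a tree $\mathcal T'$ on real inputs $\mathbf y$ as follows.

1. Reject if $\mathbf y\notin\mathcal B$.
2. Simulate $\mathcal T$ on $N\cdot w(\mathbf y)$. At each test, take the positive branch if $p>\varepsilon N^e$ and the negative branch if $p<-\varepsilon N^e$. Reject if neither holds.
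3. At a leaf, evaluate $E$, using the cost of the leaf's triangulation on $w(\mathbf y)$ in place of $\mathrm{OPT}(\mathbf y)$. Accept if the result is below $\eta$, and reject otherwise.

This tree has depth $O(d+n)$. The last test has degree at most six, so $\mathcal T'$ has bounded degree if $\mathcal T$ does.

We claim that whenever $\mathbf y$ reaches a leaf in step 2, the triangulation at that leaf is optimal for $w(\mathbf y)$. At every test on the path, $\tilde p(\mathbf y)$ is nonzero and has the sign of the branch taken. The same is true for all rational $\mathbf y'\in\mathcal B$ close enough to $\mathbf y$. For such a $\mathbf y'$, let $N'$ be a sufficiently large multiple of the common denominator of $w(\mathbf y')$. The integer input $N'w(\mathbf y')$ follows this same path in $\mathcal T$, so the triangulation is optimal for $w(\mathbf y')$. Letting $\mathbf y'\to\mathbf y$ proves the claim.

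**Counting components.** By the claim, $\mathcal T'$ accepts only points of $Z$. No point of $Y$ is rejected in step 2, so $\mathcal T'$ accepts all of $Y$. The accepted set thus lies in the union of the disjoint balls and meets each of them, so it has at least $(K!)^r$ components. Theorem 6.1 gives
$$d=\Omega(rK\log K)-O(n),$$
which is $\Omega(n\log H)$ for sufficiently large $H$. ∎
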